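# The six-vertex model on Riemann surfaces and the compactified free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the six-vertex model with weights $a=b=1$, $1\le c\le 2$ on fine subdivisions of a closed square-tiled surface of arbitrary genus. We prove that its height function converges to the compactified free field. We also prove that its partition function is asymptotic to the partition function of the compactified boson times local factors. The inputs are the convergence to the Gaussian free field in the full plane and a planar circuit estimate. No exact solution on the surface is used.

## 1. Introduction

Kenyon [Ken] proved that the height function of domino tilings converges to the Gaussian free field (GFF). On a surface of positive genus a height function acquires a random monodromy, and the expected limit is the *compactified free field*: the differential of a GFF plus an independent harmonic form with a discrete Gaussian law. Dubédat [Dub] proved this for dimers on a torus. In higher genus, Berestycki, Laslier and Ray [BLR] constructed a universal limit for Temperleyan dimers. Basok [Bas] obtained the compactified free field for dimers on flat surfaces with conical singularities, under a tightness or genericity assumption.

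These identifications compare a Kasteleyn determinant with the bosonization formula of [ABMNV], so they are confined to the free fermion value of the compactification radius. The underlying prediction is broader. The six-vertex model should give the compactified boson with a continuously varying radius [DSZ], and the partition function of this theory is known on every Riemann surface [DVV].

Far from the free fermion point, convergence to the GFF was proved only recently. Duminil-Copin, Kozlowski, Lammers and Manolescu [DKLM] treated the full plane for $\sqrt3\le c\le2$, and the preprint [OAI] extends this to $0<c\le2$. Averous, Duminil-Copin, He, Lammers and Manolescu [ADHLM] treated simply connected domains. They note that a generalization to the torus raises the problem of estimating leading eigenvalues of the transfer matrix. In higher genus there is no single transfer matrix to analyze.

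### Main results

We prove the prediction in every genus for $1\le c\le2$. This range runs from square ice, through the free fermion point $c=\sqrt2$, to the point corresponding to the Heisenberg antiferromagnet.

**Theorem A.** *On every closed square-tiled surface, the six-vertex height function converges to the compactified free field with variance parameter $1/\arcsin(c/2)$.*

**Theorem B.** *Up to factors attached to the vertices of the tiling, the partition function is asymptotic to $(\det'\Delta/\mathrm{Area})^{-1/2}$ times the theta series of the lattice of harmonic forms.*

The precise statements are Theorems 1 and 2 in Section 2.4. We do not treat $c<1$ or surfaces with boundary.

### Discussion of the proof

We first use a graphical representation that is monotone on arbitrary graphs. It gives crossing and mixing estimates that are insensitive to topology.

Next we prove a transfer principle. If a local observable is asymptotically orthogonal to everything in a half-plane of $\mathbb Z^2$, then on any surface it is asymptotically orthogonal to everything outside a square around it. This identifies the field in each cohomology class.

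The weights of the classes and the determinant both come from a sewing identity in the spirit of Segal [Seg]. The lattice model factorizes exactly along a level circuit. We force such a circuit into a thin annulus by conditioning one Gaussian variable to be large. A monotonicity argument provides an annulus in which the microscopic shape of the circuit does not matter. Comparing the lattice and continuum factorizations then gives the identity.

### Relation to earlier work

The representation in Section 3 and its planar monotonicity come from [GP, Lis, GL]. Lemma 3.5 is a version of the FKG inequality for $|h|$ from [DKMO].

The idea of surrounding an observable by four separated pieces and using reflection positivity and analyticity is due to [ADHLM], where it yields harmonicity in planar domains. It is a lattice form of the Reeh–Schlieder argument. In Section 4 the four pieces are slits along which the plane is glued to an arbitrary surface.

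## 2. Background and formulation of main results

### 2.1. The height function as a 1-form

A *square-tiled surface* $\Sigma$ is a closed oriented surface glued from finitely many unit squares. A vertex $p$ of the tiling where $d_p\neq4$ corners meet is a *cone point*. The flat metric makes $\Sigma$ a Riemann surface, and these surfaces are dense in each moduli space. Unless stated otherwise, $\Sigma$ is connected of genus $g\ge0$.

For even $N$, cut each square into $N^2$ *cells*. The resulting graph is bipartite, and we call *even* the class containing the vertices of the tiling.

A six-vertex configuration assigns increments $\pm1$ to the oriented edges, with sum zero around each cell. Locally these are the increments of a height function $h$ that is even on even vertices. A cell is a *saddle* if $h$ is constant on each of its diagonals. A configuration has weight $c^{\#\text{saddles}}$, and $Z_N(\Sigma)$ is the total weight.

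Extend $h$ to be constant on the faces of the dual graph. Then $dh$ is a closed distributional 1-form with class in $H^1(\Sigma,2\mathbb Z)$. Let $\psi_N$ be its harmonic representative. We write
$$\langle u,u'\rangle=\int u\wedge *u',\qquad X_N(u)=\langle dh,u\rangle,\qquad h(\varphi)=\int h\varphi .$$
The Laplacian $\Delta$ is nonnegative, so locally $X_N(df)=h(\Delta f)$.

### 2.2. Compactified free field

Put $v=1/\arcsin(c/2)$. Let $\phi$ be the GFF on $\Sigma$ with $\operatorname{Var}\langle d\phi,df\rangle=v\|df\|^2$. Let $\psi$ be an independent harmonic form with periods in $2\mathbb Z$ and law proportional to $\exp(-\|\psi\|^2/2v)$. The compactified free field is $d\phi+\psi$. For $c=\sqrt2$, half of it is the field of [Bas] with zero shift.

To define determinants, smooth the metric conformally within distance $1/100$ of each cone point, in a rotationally symmetric way depending only on the angle. With $\det'$ denoting the zeta-regularized determinant, set
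$$\mathcal Z(\Sigma,\psi)=\Big(\frac{2\,\mathrm{Area}(\Sigma)}{\pi v\,\det'\Delta}\Big)^{1/2}e^{-\|\psi\|^2/2v}.$$
For disconnected surfaces we take the product over components.

### 2.3. Planar inputs

**(P1)** Consider the model on the $M\times L$ torus, conditioned to have zero monodromy along the cycle of length $L$. Let $M\to\infty$ and then $L\to\infty$ through even values. Under the limiting plane measure, as the mesh tends to zero, the variables $h(\varphi)$ with $\varphi\in C_c^\infty$, $\int\varphi=0$, converge jointly to the centered Gaussian field with covariance $-\frac v{2\pi}\log|x-y|$.

This is the main theorem of [DKLM] for $\sqrt3\le c\le 2$, and [OAI, Theorem 1.1] for the whole range. Our proof applies to each $c\in[1,2]$ for which (P1) holds.

**(P2)** [DKMO, Theorem 1.4]. Let $1\le c\le2$ and $k,\ell>0$. Take a domain containing $(-2n,2n)^2$, with boundary heights bounded by $\ell$ in absolute value. For large $n$, the probability of a circuit with $h\ge k$ surrounding $(-n,n)^2$ inside $(-2n,2n)^2$ is at least a positive constant depending only on $c,k,\ell$.

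### 2.4. Formulation of main results

Fix $c\in[1,2]$.

**Theorem 1.** *Let $\Sigma$ be a square-tiled surface and $u_1,\dots,u_k$ smooth 1-forms. As $N\to\infty$ through even values,*
$$\big(X_N(u_1),\dots,X_N(u_k),\psi_N\big)\ \Longrightarrow\ \big(\langle d\phi+\psi,u_1\rangle,\dots,\langle d\phi+\psi,u_k\rangle,\psi\big).$$

**Theorem 2.** *There are positive numbers $a_N(d)$, $d\ge1$, such that for every square-tiled surface $\Sigma$, as $N\to\infty$ through multiples of $8$,*
$$Z_N(\Sigma)=(1+o(1))\prod_p a_N(d_p)\sum_{\psi\in H^1(\Sigma,2\mathbb Z)}\mathcal Z(\Sigma,\psi).$$
*The product runs over all vertices of the tiling.*

In particular, if two tilings have the same vertex degrees, the ratio of their partition functions converges to the ratio predicted by conformal field theory.

*Remark.* Let $\rho$ be the normalized $MN$-th power of the transfer matrix on a ring of $LN$ sites, and let $I,J$ be disjoint closed arcs with endpoints at multiples of $N$. For an integer $n\ge2$, the Rényi ratio $\operatorname{tr}\rho_{I\cup J}^n/(\operatorname{tr}\rho_I^n\operatorname{tr}\rho_J^n)$ is a ratio of partition functions of branched covers of a torus, in which the factors $a_N$ cancel. Theorem 2 shows that it converges to the compact boson expression, a finite temperature form of the prediction of [CCT].

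### 2.5. Organization of the paper

Section 3 contains the a priori estimates and Section 4 the transfer principle. Section 5 identifies the scalar component, Section 6 proves the sewing identity, and Section 7 deduces the theorems. Constants $C,\alpha>0$ depend on $c$ and on fixed geometric data, never on the mesh.

## 3. Crossing estimates and mixing

### 3.1. A representation on arbitrary graphs

Let $H$ be a finite graph with signs $t_{xy}=\pm1$ on its edges. For spins $\sigma_x=\pm1$ put $E(\sigma)=\{xy:\sigma_x\sigma_y=t_{xy}\}$. Consider triples $(\sigma,\omega,\eta)$ with $\eta\subset\omega\subset E(\sigma)$ and all degrees of $\eta$ even. Give such a triple the weight $(c-1)^{|E(\sigma)\setminus\omega|}$, where $0^0=1$, and let $\mu_H$ be the resulting probability measure. The total weight is
$$\mathsf Z(H)=\sum_{\sigma,\omega}2^{b(\omega)}(c-1)^{|E(\sigma)\setminus\omega|}=\sum_{\sigma,\eta}c^{|E(\sigma)\setminus\eta|}=\sum_\sigma\mathbb E_\tau\prod_{xy\in E(\sigma)}(c+\tau_x\tau_y).\tag{3.1}$$
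Here $b$ is the dimension of the cycle space and the $\tau_x$ are independent uniform signs.

The last expression is a nearest-neighbor (Ashkin–Teller) spin model with nonnegative weights. A local function of $(\sigma,\eta)$ is inserted in it by weighting the terms in the expansion of the corresponding edge factors. Given $(\sigma,\omega)$, the set $\eta$ is a uniform even subgraph of $\omega$. Edges of $\omega$ are called *open*. Away from negative edges, an open path has constant spin and is called a $+$ or $-$ path.

Let $H_N$ be the graph of even diagonals of cells. Paths of odd diagonals are *odd paths*. Locally, put $\sigma=(-1)^{h/2}$, and let $\eta$ consist of the even diagonals whose crossing odd diagonal has unequal heights. The saddles then correspond to $E(\sigma)\setminus\eta$. On a connected region, $(\sigma,\eta)$ determines $dh$ up to a global sign.

Globally, represent each $t\in H^1(\Sigma,\mathbb Z/2)$ by a cocycle of negative edges, obtaining a signed graph $H_N^t$. When the increments are reconstructed from $(\sigma,\eta)$ along a loop $\beta$, they return multiplied by $(-1)^{t(\beta)+\eta\cdot\beta}$. Identifying homology with cohomology, we get
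$$Z_N(\Sigma)=\sum_t\mathsf Z(H_N^t)\,\mu_{H_N^t}([\eta]=t).\tag{3.2}$$

The edge weight in the spin model equals
$$\tfrac12\big(c+1+(c-1)t_{xy}\sigma_x\sigma_y+\tau_x\tau_y+t_{xy}\sigma_x\sigma_y\tau_x\tau_y\big).$$
Expanding the product gives $\mathsf Z(H_N^t)\le\mathsf Z(H_N^0)$. Also $\mu_{H_N^0}([\eta]=0)\ge4^{-g}$, since $\eta$ is conditionally uniform in a vector space. Thus, modulo $h\mapsto-h$, the six-vertex measure is a combination of the measures $\mu_{H_N^t}(\,\cdot\,;[\eta]=t)$ with coefficients at most $4^g$. The event $[\eta]=t$ can be read outside any disc, and negative edges can be moved off any disc.

In terms of heights, $\omega$ consists of $\eta$ and of each even diagonal of a saddle independently with probability $1/c$. We use two facts repeatedly.

* **Markov property.** A cell with an open diagonal has weight $1$ and imposes no relation between its odd corners. Hence $h$ is constant on an open circuit, and the weights on its two sides factorize.
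* **Duality.** An odd path passing from below to above an even level $k$ crosses an edge of $\eta$ of height $k$. Hence an annulus on which $h$ is single-valued contains an essential open circuit of height $k$, unless it is crossed by an odd path on which $h-k$ has constant sign.

### 3.2. Monotonicity and mixing

Order configurations by $(\sigma,\omega^+,-\omega^-)$, where $\omega^\pm$ is the set of open edges of spin $\pm$. For a vertex set $R$, let $\mu_R^-$ be the measure obtained by identifying all vertices outside $R$ to one vertex of spin $-$.

**Lemma 3.1.** *(i) Without negative edges, $(\sigma,\omega)$ is positively associated, also after fixing some spins.*

*(ii) Suppose that no negative edge touches $R$. Conditionally on the spins outside $R$ and on the edges not touching $R$, the configuration dominates $\mu_R^-$.*

*Proof.* By (3.1), the conditional odds of $\sigma_x=+$ given the other spins are $\langle P_+\rangle/\langle P_-\rangle$. Here
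$$P_\pm=\mathbb E_{\tau_x}\prod_{y\sim x,\ \sigma_y=\pm}(c+\tau_x\tau_y),$$
and the brackets refer to the ferromagnetic Ising model $\tau$ on the edges of $E(\sigma)$ not touching $x$. The $P_\pm$ are even polynomials with nonnegative coefficients. By Griffiths' inequality, their expectations increase when edges are added or vertices are identified.

In (i) the odds are therefore increasing in $\sigma$, which is the FKG lattice condition. Given $\sigma$, the sets $\omega^\pm$ are independent FK-Ising configurations on $\{\sigma=\pm\}$. Each is associated and increasing in its vertex set. This proves (i).

In (ii), bound $\langle P_+\rangle$ from below by deleting everything outside $R$. Bound $\langle P_-\rangle$ from above by identifying all vertices outside $R$. The resulting odds are those of $\mu_R^-$, so Holley's criterion applies. The same two operations compare $\omega^+$ and $\omega^-$. ∎

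**Lemma 3.2.** *Let $K$ be a finite connected graph drawn in an open set $U$ without negative edges. For large $N$, conditionally on $(\sigma,\omega)$ outside $U$, there is a $+$ open copy of $K$, homotopic to it in $U$, with probability at least $p(K,U)>0$. In a small disc, an annulus with radii $1/N\le r<R$ contains an essential $+$ circuit with conditional probability at least $1-C(r/R)^\alpha$. The same holds for spin $-$.*

*Proof.* On a square, $\mu_R^-$ is the height model with boundary height $2$. By (P2), with probability at least $p_0>0$ a circuit with $h\ge5$ surrounds the middle third of the square. By duality, so does an open circuit of height $4$, which is a $+$ circuit.

Move $K$ off the cone points and cover it by the middle thirds of $m$ small squares. By Lemma 3.1, all of these are surrounded with conditional probability at least $p_0^m$. The circuits that do not lie inside others form a connected set following $K$. This bound is scale invariant, and applying it at successive dyadic scales gives the second claim. ∎

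A *boundary condition* consists of spins on the boundary vertices and a partition of these vertices recording exterior open connections.

Let $A$ be a disjoint union of lattice annuli, each divided into an inner and an outer half. Let $C^+$ be the event that all inner halves contain essential $+$ circuits, and $C^-$ the event that all outer halves contain essential $-$ circuits. Let $p$ be a lower bound for their conditional probabilities, as in Lemma 3.2. Write $\mathsf Z^{\xi\zeta}$ for the partition function of $A$ with inner condition $\xi$ and outer condition $\zeta$. We require the blocks of $\xi$ to have constant spin.

**Lemma 3.3.** $\ \mathsf Z^{\xi\zeta}\mathsf Z^{\xi'\zeta'}\le p^{-8}\,\mathsf Z^{\xi\zeta'}\mathsf Z^{\xi'\zeta}$.

*Proof.* Join each pair of inner boundary vertices by a path of length two. Every $\xi$ is induced by a configuration $E$ of positive weight on this added graph. So it suffices to show that $\mu^\zeta(E)\le p^{-4}\mu^{\zeta'}(E)$.

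For a family $\gamma$ of circuits, one in each inner half, let $D_\gamma$ be the event that they are $+$ open. On $D_\gamma\cap C^-$, no two of them are connected on their outer sides. Decomposing according to the innermost $+$ circuits gives
$$p^2\mu^\zeta(E)\le\mu^\zeta(E\cap C^+\cap C^-)=\sum_\gamma f(\gamma)\,\mu^\zeta(D_\gamma\cap C^-),$$
with $f\ge0$ independent of $\zeta$.

Now condition on the outermost $-$ circuits of the outer halves and on their exterior. Let $R$ be the set of vertices inside them. On $C^+$ these circuits cannot be connected through $R$, so their exterior connections do not matter. The conditional probability of $D_\gamma$ is thus at most
$$\mu_R^-(D_\gamma\mid C^+)\le p^{-1}\mu_R^-(D_\gamma)\le p^{-1}\mu^{\zeta'}(D_\gamma)\le p^{-2}\mu^{\zeta'}(D_\gamma\cap C^-),$$
using Lemma 3.1(ii). Sum over $\gamma$. ∎

Summing over boundary conditions gives the form we use. *Changing the graph on one side of $A$ changes the law of $(\sigma,\omega)$ on the other side by a factor at most $p^{-8}$. It multiplies $\mathsf Z$ by a number that, up to a factor $p^{-8}$, does not depend on the other side.*

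For thick annuli $p$ is close to $1$, and on $C^+\cap C^-$ no open path crosses $A$. Hence $\mu_\Lambda$ converges to a measure $\mu$ without infinite open clusters as $\Lambda\uparrow\mathbb Z^2$, whatever the exterior.

This is the measure of (P1). Indeed, the balanced torus measure is obtained from the measures in (3.2) by restricting to events that can be read outside any given square. The coefficients stay bounded, because a $+$ circuit around the torus forces balance and has probability bounded below.

### 3.3. Dirichlet domains

A *Dirichlet domain* $B$ is a disc bounded by a circuit $\gamma$ of $H_N$, or an annulus bounded by two circuits $\gamma,\gamma'$. It may contain cone points. We assume that $B$ lies in a fixed compact part of a fixed open disc or annulus $U$. In the annular case we also assume that it contains a fixed essential subannulus of $U$.

Let $\mathbb P_B^j$ be the height measure with $h=0$ on $\gamma$ and $h=j$ on $\gamma'$, and let $Z_B^j$ be its partition function. Let $\mathbb P_B^+$ and $\mathbb P_B^-$ be the mixtures with weights $Z_B^j$ over $j\equiv0$ and $j\equiv2\pmod4$. For a disc there is only $\mathbb P_B^+=\mathbb P_B^0$. Put $\delta_x=\operatorname{dist}(x,\gamma)+1/N$.

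**Lemma 3.4.** *The following hold uniformly in $B$.*

1. *The largest number $n(r)$ of nested open circuits with alternating spins and diameters at least $r$ has an exponential tail.*
2. *For fixed $j$, the probability of $h|_{\gamma'}=j$ under the corresponding $\mathbb P_B^\pm$ is bounded below, and $Z_B^j\asymp Z_B^0$.*
3. *With $d=\operatorname{dist}(x,y)$, we have $|\mathbb E_B^\pm[h(x)h(y)]|\le C\log(C/d)\min(1,\delta_x/d)^\alpha$.*
4. *If $|G|\le1$ depends only on heights at distance at least $r$ from $x$, then $|\mathbb E_B^\pm[G\,h(x)]|\le C_r\,\delta_x^\alpha$.*

*Proof.* Under $\mathbb P_B^\pm$, the pair $(\sigma,\omega)$ has the law $\mu_U$ conditioned to be $+$ open on and beyond $\gamma$, and $\pm$ open on and beyond $\gamma'$.

Draw $U$ in the plane with $\gamma$ on the outside. Call $\gamma$ generation $0$. Generation $k+1$ consists of the outermost open circuits of opposite spin inside the circuits of generation $k$. By duality, heights of consecutive circuits differ by $\pm2$. Moreover, the height of a vertex differs by at most $2$ from that of the last circuit enclosing it.

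Reflecting $h$ inside an open circuit, about the height of that circuit, preserves the measure and $(\sigma,\omega)$. So, given $(\sigma,\omega)$, the steps $\pm2$ are independent and symmetric.

(1) Condition on a generation having the spin of $\gamma'$, say $+$, and declare its exterior $+$ open. This is $\mu_U$ conditioned on an increasing event. By Lemmas 3.1(i) and 3.2, with probability bounded below there is a $+$ grid of mesh much smaller than $r$. The next generation then has no circuit of diameter $r$, which gives the exponential tail.

The same argument in a ball of radius $Cr$ gives a tail, uniform in $r$, for the number of generations around $x$ with diameter in $[r,2r]$. Hence the number $k$ of generations enclosing both $x$ and $y$ has $L^2$ norm at most $C\log(C/d)$.

(2) The number of generations around $\gamma'$ is tight. By Lemma 3.2 it is at least $|j|/2$ with probability bounded below. The independence of the steps gives the first claim. Lemma 3.3 and spin flip show that the total weights of $\mathbb P_B^+$ and $\mathbb P_B^-$ are comparable, which gives the second.

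(3) and (4). Averaging over reflections gives $|\mathbb E[h(x)h(y)\mid\sigma,\omega]|\le4k+4$. Averaging over reflections in small circuits gives $|\mathbb E[Gh(x)\mid\sigma,\omega]|\le2n(r/C)+2$.

By Lemmas 3.1(i) and 3.2, for small $\rho$ the extended configuration has, with probability at least $1-C(\delta_x/\rho)^\alpha$, a $+$ circuit around $x$ that lies within distance $\rho$ and has height $0$. Take $\rho$ to be a small multiple of $d$ or of $r$. On this event both conditional expectations vanish, by reflection inside the circuit. The Cauchy–Schwarz inequality finishes the proof. ∎

For the next lemma, write $Z_B(\gamma)$ for $Z_B^j$ as a function of $\gamma$. Write $Z(\gamma,\ell)$ for the partition function between two circuits, both at height $0$.

**Lemma 3.5.** *Let $\gamma,\tilde\gamma,\ell$ be parallel circuits, in this order going into $B$. Then*
$$Z_B(\tilde\gamma)\,Z(\gamma,\ell)\le Z_B(\gamma)\,Z(\tilde\gamma,\ell).$$

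*Proof.* Contract $\gamma'$ to one even vertex. Let $a$ be a nonnegative height function vanishing on $\gamma$, and $S$ a set of cells on whose even diagonals $a=0$. Define
$$w(a,S)=\prod_{\text{diagonals }xy}c^{-|a(x)-a(y)|/2}\ \sum_\varsigma\ \prod_{q\notin S}c^{-\mathbf 1[\varsigma\text{ differs at the odd corners of }q]}.$$
Here $\varsigma$ ranges over the signs on odd vertices that are constant around each even vertex with $a>0$. Up to a factor $c$ for each cell outside $S$, this is the weight of the event that $|h|=a$ and the diagonals of $S$ are open.

The first factor is log-supermodular in $a$. The sum is a ferromagnetic Ising partition function, so by Griffiths' inequality it is log-supermodular in its couplings. Each coupling either increases with a single value $a(x)$ or decreases with a single indicator $\mathbf 1[q\in S]$. Therefore
$$w(a,S)\,w(a',S')\le w(a\vee a',S\cap S')\,w(a\wedge a',S\cup S').$$

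Let $S$ be the cells from $\gamma$ up to and including $\tilde\gamma$, and $S'$ the cells on and beyond $\ell$. Require $a(\gamma')=|j|$ and $a'(\gamma')=0$. The four functions theorem [AD] gives the claim. The powers of $c$ and the powers of $2$ coming from free signs are the same on both sides. ∎

## 4. Transfer from the plane

Identify the even graph of a flat region with $\mathbb Z^2$, and put $Q_r=[-rn,rn]^2$.

**Proposition 4.1.** *Let $0<a<b$. Let $F_n$ be uniformly bounded functions of $(\sigma,\eta)$ in $Q_a$. Suppose that*
$$\mu\big(F_n\cdot\overline{F_n\circ\vartheta_n}\big)\to0,$$
*where $\vartheta_n$ is the reflection in a vertical lattice line to the left of $Q_a$, at distance $O(n)$. Let $\mathcal H_n$ be arbitrary signed graphs that contain $Q_b$, without negative edges and attached to the rest along its boundary. Let $G_n$ be uniformly bounded functions of $(\sigma,\eta)$ outside $Q_b$. Then $\mu_{\mathcal H_n}(F_nG_n)\to0$.*

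*Proof.* We omit the index $n$. Put $\rho=(a+b)/2$ and fix a small $\varepsilon>0$. The four *slits* are the sides of $Q_\rho$, shortened by $\varepsilon n$ at each end.

To open a slit, delete the edges of its line that touch it, and split each of its vertices in two, one on each bank. Given two slit graphs $\mathcal X,\mathcal Y$, form $\mathcal X\#\mathcal Y$ by identifying the banks of corresponding slits in pairs and restoring the edges along the banks.

Apply Lemma 3.3 to the two annuli around a slit, one in each graph. It shows that gluing along one slit multiplies the partition function by a number $\kappa_n$, up to a factor $C_\varepsilon$, whatever the rest of the graph is. The two ways of pairing the banks are locally isomorphic by a reflection, so the same $\kappa_n$ serves for both. Thus
$$\mathsf Z(\mathcal X\#\mathcal Y)\asymp_\varepsilon\kappa_n^4\,\mathsf Z(\mathcal X)\,\mathsf Z(\mathcal Y).\tag{4.1}$$

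*Step 1. Gluing the plane to $\mathcal H$.* Let $\Lambda$ be a large box carrying $F$, and let $\mathcal H$ carry $G$. Form $\Lambda\#\mathcal H$ by joining the inner banks of each graph to the outer banks of the other. Outside the $2\varepsilon n$-neighborhoods of the eight corners, this graph is isomorphic to $\mathcal H\sqcup\Lambda$. Under this isomorphism both $F$ and $G$ lie in $\mathcal H$.

By Lemma 3.3, the laws of $(\sigma,\omega)$ on the two graphs, outside the $\sqrt\varepsilon n$-neighborhoods of the corners, agree up to a factor $1+o_\varepsilon(1)$. By Lemma 3.2, with probability $1-o_\varepsilon(1)$ no open cluster joins these neighborhoods to the supports of $F$ and $G$. On that event the conditional laws of $\eta$ on the supports agree. Hence, uniformly in large $n$ and $\Lambda$,
$$\mu_{\mathcal H}(FG)=\mu_{\Lambda\#\mathcal H}(FG)+o_\varepsilon(1).\tag{4.2}$$

*Step 2. Doubling.* In the spin form of (3.1),
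$$\mathsf Z(\mathcal X\#\mathcal Y)=\sum_sw(s)\,\mathsf Z_{\mathcal X}(s)\,\mathsf Z_{\mathcal Y}(s),$$
where $s$ denotes the spins $(\sigma,\tau)$ on the banks and $w\ge0$. Insert $F$ and $G$, apply the Cauchy–Schwarz inequality, and use (4.1). This gives
$$|\mu_{\Lambda\#\mathcal H}(FG)|^2\le C_\varepsilon\,\mu_{\Lambda\#\Lambda}(F\otimes\bar F),\tag{4.3}$$
where in $\Lambda\#\Lambda$ inner banks are joined to inner banks. It remains to show that the right side tends to zero when $\Lambda\uparrow\mathbb Z^2$ and then $n\to\infty$.

*Step 3. Reflection positivity.* Work with the spin model on two copies of $\mathbb Z^2$. An *insertion* $I$ replaces finitely many edge factors by some function of the spins at their endpoints. Both $F\otimes\bar F$ and the gluing along a slit are insertions.

Let $\langle I\rangle$ be the limit, as $\Lambda\uparrow\mathbb Z^2$, of the modified partition function divided by $\mathsf Z(\Lambda)^2$. Expanding the unmodified edges in $\omega$ shows that this ratio is the expectation of a bounded function of the boundary condition induced on the support of $I$. So the limit exists, has the symmetries of the lattice, and stays bounded when parts of $I$ are translated away.

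A horizontal, vertical or diagonal line of sites separates the lattice, and the weights are nonnegative. If $\vartheta$ is the reflection in such a line, then $\|I\|^2:=\langle I\cdot\vartheta\bar I\rangle\ge0$ for $I$ on one side of it. As in [OS], translation by the normal lattice vector $e$ is then a self-adjoint contraction. Let $I,J$ lie on opposite sides, with $e$ pointing towards $I$. The spectral theorem gives
$$\langle(I+2ke)\cdot J\rangle=\int_{[0,1]}\lambda^k\,dm(\lambda)\quad(k\ge0),\qquad |m|([0,1])\le\|I\|\,\|J\|.\tag{4.4}$$

Now allow the four slits to have arbitrary centers $z=(z_1,\dots,z_4)$. Let $S_i(z_i)$ denote the gluing insertions and put
$$K_n(z)=\Big\langle F\otimes\bar F\cdot\prod_i\kappa_n^{-1}S_i(z_i)\Big\rangle.$$
Suppose that the five objects and a line are at mutual distances of order $n$. Then the products of the insertions on either side of the line have bounded norms. To see this, bound $F$ by its supremum and apply Lemma 3.3 to each slit and its mirror image.

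*Step 4. Analytic continuation.* Call a position $z\in(\mathbb R^2)^4$ of disjoint objects *null* if $K_n(z_n)\to0$ whenever $z_n/n$ converges to a point sufficiently close to $z$. If all slits lie strictly to the left of the line of $\vartheta_n$, the position is null. This follows from (4.4), because $\|F\otimes\bar F\|=|\mu(F\cdot\overline{F\circ\vartheta_n})|$.

Suppose that a line separates some of the slits from the other objects, and that translating these slits away from the line leads to a null position. Then the initial position is null too. Indeed, by (4.4), $K_n$ is interpolated along the translation by uniformly bounded holomorphic functions of $k/n$ on a half-plane. Since the separation is strict, we may start slightly earlier, so that the initial position is an interior point. Every subsequential limit vanishes on a real interval, hence identically.

It remains to exhibit such moves. Each slit is separated from the other objects by a line parallel to it. So we can first move the north, east, west and south slits to $L(0,1)$, $L(1,0)$, $L(-1,0)$, $L(0,-1)$, with $L$ large. Then continue as follows, in units of $L$.

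| Slits in the half-plane | Translation | New positions (north, east, west, south) |
|---|---|---|
| $x+y>1/2$ | $(1,1)$ | $(1,2),\ (2,1),\ (-1,0),\ (0,-1)$ |
| $y>1/2$ | $(0,2)$ | $(1,4),\ (2,3),\ (-1,0),\ (0,-1)$ |
| $y-x>1/2$ | $(-3,3)$ | $(-2,7),\ (-1,6),\ (-4,3),\ (0,-1)$ |
| $x+y<-1/2$ | $(-1,-1)$ | $(-2,7),\ (-1,6),\ (-5,2),\ (-1,-2)$ |

The final position is null, hence so is the original one. By (4.1), the right side of (4.3) tends to zero. Now let $\varepsilon\to0$ in (4.2). ∎

Taking $F_n$ to be an indicator gives **contiguity**: events in $Q_a$ whose plane probability tends to zero also have probability tending to zero on $\mathcal H_n$.

Let $\mathbb E$ refer either to the six-vertex measure on $\Sigma$ or to $\mathbb P_B^\pm$. Let $Q$ be a fixed square with sides parallel to the edges of $H_N$, at positive distance from the cone points and from $\partial B$.

**Proposition 4.2.** *Let $f$ be smooth and supported in the interior of $Q$, and let $u$ be a smooth 1-form. Let $G_N$ be uniformly bounded functions of the increments outside $Q$. Then*
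$$\mathbb E\big[G_Ne^{iX_N(u+df)}\big]-e^{-v\langle u,df\rangle-v\|df\|^2/2}\,\mathbb E\big[G_Ne^{iX_N(u)}\big]\to0.\tag{4.5}$$

*Proof.* Fix a square $Q''$ in the interior of $Q$ that contains $\operatorname{supp}f$ in its own interior. Let $Q'\subset Q''$ be the concentric square at distance $\varepsilon$ from $\partial Q''$. Split $u=u_1+u_2+u_3$, with $u_1$ supported in $Q'$, with $u_3$ supported outside $Q''$, and with $u_2$ supported near $\partial Q''$ and $\|u_2\|=o_\varepsilon(1)$. By (P1) and contiguity, $X_N(u_2)\to0$ in probability as $N\to\infty$ and then $\varepsilon\to0$. So it suffices to bound $\mathbb E[FG']$, where $G'=G_Ne^{iX_N(u_3)}$ and
$$F=e^{iX_N(u_1)}\big(e^{iX_N(df)}-e^{-v\langle u,df\rangle-v\|df\|^2/2}\big).$$

For the plane GFF, a Gaussian computation shows that $F$ is orthogonal to $e^{iX(u')}$ for every $u'$ supported off $\operatorname{supp}f$. Thus $F$ has conditional mean zero given the gradient there.

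Since $(\sigma,\eta)$ determines $dh$ only up to sign, we fix the sign on each side of the gap. Let $Y$ be the pairing of $dh$ with $\varepsilon^{-1}\chi_1(x/\varepsilon)\chi_2(y)\,dy$, where the $\chi_i$ are bump functions, placed just inside the right side of $Q'$. Let $Y'$ be its translate by $O(\varepsilon)$ lying outside $Q''$. For the GFF, $\operatorname{Var}Y$ has a positive limit as $\varepsilon\to0$, while $\operatorname{Var}(Y-Y')\to0$. By contiguity, $s=\operatorname{sgn}Y$ and $s'=\operatorname{sgn}Y'$ are equal and nonzero with probability $1-o_\varepsilon(1)$ for large $N$. The symmetry $h\mapsto-h$ gives
$$\mathbb E[FG']=\tfrac12\sum_\pm\mathbb E\big[F(\pm s\,dh)\,G'(\pm s'dh)\big]+o_\varepsilon(1).$$

The two factors are now functions of $(\sigma,\eta)$, in $Q'$ and outside $Q''$ respectively. By (P1) and the vanishing conditional mean, the first factor satisfies the hypothesis of Proposition 4.1. The constraint $[\eta]=t$, or the values of the boundary spins, can be included in the second factor. Proposition 4.1 concludes the proof. ∎

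## 5. The scalar component

**Proposition 5.1.** *On $\Sigma$, the sequence $\psi_N$ is tight. Moreover, (4.5) holds for all smooth $f$ and $u$, if $G_N$ is a uniformly bounded function of $\psi_N$ and of the increments in a closed set disjoint from $\operatorname{supp}f$.*

*Proof.* By (P1), contiguity and a partition of unity, $X_N(u)$ is tight whenever $u$ vanishes near the cone points. The periods of $\psi_N$ are of this form.

Suppose that $f$ vanishes near the cone points. Split it into pieces supported in small squares, and apply Proposition 4.2 to one piece at a time. This is allowed because $\psi_N$ can be read outside any small square.

For general $f$, let $z$ be a conformal coordinate at a cone point. Put $f_\varepsilon=f\cdot\chi(\log|z|/\log\varepsilon)$, where $\chi$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $f-f_\varepsilon$ vanishes near the cone point, and $\|df_\varepsilon\|\to0$. In the coordinate $z$, the measure $|\Delta f_\varepsilon|$ has mass $O(1/|\log\varepsilon|)$ and density $O(\varepsilon^{-4})$.

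With probability $1-o_\varepsilon(1)$, an open circuit in a fixed coordinate disc surrounds $\{|z|\le\varepsilon\}$. Conditionally on the outermost one, Lemma 3.4(3) bounds the second moment of $X_N(df_\varepsilon)$ by $C/|\log\varepsilon|$. So $f_\varepsilon$ is negligible. ∎

**Proposition 5.2.** *Let $B_N$ be Dirichlet domains whose complements converge in the Hausdorff metric to the complement of an open set $O$. Extend $h$ by its boundary values. Under $\mathbb P_{B_N}^j$, the variables $h(\varphi)$ converge jointly to those of $\phi_O+\mathfrak h$. Here $\phi_O$ is the Dirichlet GFF, with covariance $v$ times the Green function $\mathcal G$ of $O$, and $\mathfrak h$ is harmonic in $O$ with boundary values $0$ and $j$.*

*Proof.* Lemma 3.4(2),(3) bounds the second moments. Applied at both boundary components, it also shows that thin neighborhoods of the boundary and of the cone points contribute negligibly. So it suffices to identify a subsequential limit $\Gamma$ on test functions $\varphi$ compactly supported in $O$ away from the cone points.

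Put $\Phi(\varphi)=\mathbb E e^{i\Gamma(\varphi)}$, and define the distribution $J=\mathbb E[e^{i\Gamma(\varphi)}\Gamma]$. Given a small square $Q$, we can write $h(\varphi)$ as $X_N(u)$ plus a function of the increments outside $Q$, where $d^*u=\varphi$ on $Q$. The event $h|_{\gamma'}=j$ can also be read outside $Q$. Apply (4.5) to $tf$, pass to the limit, and differentiate at $t=0$. This gives
$$\Delta J=iv\,\Phi(\varphi)\,\varphi$$
away from the cone points.

By Lemma 3.4(4), $J$ is bounded near the cone points, so these singularities are removable. By the same estimate, $J$ has boundary values $0$ and $j\Phi(\varphi)$. Every boundary point of $O$ is regular, since it lies in a nontrivial continuum of the complement. The maximum principle gives $J=\Phi(\varphi)(\mathfrak h+iv\mathcal G\varphi)$. Therefore
$$\frac d{dt}\Phi(t\varphi)=\Phi(t\varphi)\Big(i\int\mathfrak h\varphi-tv\int\varphi\,\mathcal G\varphi\Big),$$
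which identifies the characteristic function. ∎

## 6. The sewing identity

### 6.1. Marked surfaces

A *marked surface* is a possibly disconnected square-tiled surface with prescribed even jumps across finitely many disjoint simple closed curves. The jumps determine a class $\psi$. Height functions with these jumps correspond to configurations of class $\psi$, together with an additive constant in $2\mathbb Z$ on each component. Let $Z_N(\Sigma,\psi)$ be the weight of the class, and put
$$W_N=Z_N(\Sigma,\psi)/\mathcal Z(\Sigma,\psi).$$

Let $\nu_N$ be the weighted counting measure on these height functions, divided by $Z_N(\Sigma,\psi)$. Let $\nu$ be the law of $\phi+\int\psi$, with the additive constant on each component distributed according to $\frac12$ times Lebesgue measure.

**Lemma 6.1.** *(i) For each class $\psi$, the probability of $\psi_N=\psi$ is bounded below for large $N$.*

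*(ii) We have $\nu_N\to\nu$ on bounded continuous functions of finitely many $h(\varphi)$ that are compactly supported in one average of $h$ on each component.*

*Proof.* We may assume that $\Sigma$ is connected.

(i) Under $\mu_{H_N^0}$, with probability bounded below, $[\eta]=0$ and there is a $+$ copy of any fixed graph carrying $H_1(\Sigma)$. Then $\psi_N=0$.

Any other class is $j$ times the dual of a simple closed curve, with $j$ even. Take an annulus around this curve and two separated concentric subannuli in it. Include in the graph the cores of the subannuli and a path crossing both. All essential open circuits of the subannuli then have the same height.

Take the outermost pair of such circuits, one in each subannulus, and let $B$ be the domain between them. Replace the configuration in $B$ by one with height difference $j$. The pair can be recovered from the exterior, and the class becomes $\psi$. The total weight is multiplied by $Z_B^j/Z_B^0$, which is bounded below by Lemma 3.4(2).

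(ii) Write a smooth form as $u=df+*\beta$ with $\beta$ closed. Then $X_N(u)=X_N(df)+\langle\psi_N,u\rangle$. By (i) and Proposition 5.1, conditionally on $\psi_N=\psi$ the form $dh$ converges to $d\phi+\psi$.

It remains to show that an average $h(\varphi)$, with $\int\varphi=1$, is asymptotically uniform modulo $2$ and independent of this limit. Fix an integer $k\ne0$ and a form $u$. Let $\varphi_\varepsilon$ be a probability density in a ball of radius $\varepsilon$. Write $h(\varphi)=h(\varphi_\varepsilon)+X_N(u_\varepsilon)$, where $d^*u_\varepsilon=\varphi-\varphi_\varepsilon$. The variable $e^{i\pi kh(\varphi_\varepsilon)}$ depends only on the increments in the ball.

Choose logarithmic cutoffs $f_\varepsilon$ equal to $1$ near the ball, with shrinking supports and $\|df_\varepsilon\|\to0$. Apply Proposition 5.1 with the form $u+\pi ku_\varepsilon$ and the function $t(1-f_\varepsilon)$, and let $\varepsilon\to0$. We obtain
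$$\limsup_N\big|\mathbb E\big[e^{i\pi kh(\varphi)+iX_N(u)};\psi_N=\psi\big]\big|\le e^{\pi vkt}.$$
Since $t\in\mathbb R$ is arbitrary, the left side is zero. ∎

### 6.2. Replacing a piece of the surface

Let $B_1,B_2$ be compact pieces of marked surfaces whose components are discs or annuli. They may contain cone points, and they may have jumps across the cores of annular components. Suppose that they are identified along a collar $T=\bigsqcup_iT_i$ of their boundaries, which is free of cone points and jumps.

**Proposition 6.2.** *Let $A$ and $A'$ be pieces, each of which completes $B_1$ and $B_2$ to closed marked surfaces. Then*
$$\frac{W_N(A\cup B_1)}{W_N(A\cup B_2)}\cdot\frac{W_N(A'\cup B_2)}{W_N(A'\cup B_1)}\longrightarrow1.$$

*Proof.* Parametrize $T_i$ by $[0,4]\times S^1$, with $0$ on the side of $A$. Let $\ell$ be the union of the circles $\{3\}\times S^1$, and $T'$ the union of the annuli $(0,3)\times S^1$. Fix probability densities $\varphi_i$ in the part $(0,1)\times S^1$ of $T_i$.

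Components that do not meet $T$ cancel, so we discard them. The index $k=1,2$ refers to $A\cup B_k$. Fix $\varepsilon>0$. We pass to subsequences freely.

*Step 1. The continuum identity.* There is a function $R>0$ of the trace of the field on $\ell$, independent of $A$, such that
$$\mathcal Z_1\nu_1=R\,\mathcal Z_2\nu_2\quad\text{on fields restricted to }T'.\tag{6.1}$$
This is the usual sewing property of the free field. We recall its derivation.

Add a mass term $\lambda\int h^2$ to the Dirichlet energy. Let $S_k(\xi)$ be the minimal energy beyond $\ell$ in $B_k$, given the trace $\xi$ and the jumps. Its quadratic part is the Dirichlet-to-Neumann operator $D_k$. The difference $D_1-D_2$ is smoothing, because the pieces agree near $\ell$. Define $S_A$ and $D_A$ in the same way on the other side of $\ell$.

The trace is Gaussian with action $(S_A+S_k)/2v$. Given the trace, the law of the field in $T'$ does not depend on $k$. The two laws are equivalent, with density
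$$\det\big(1+(D_A+D_2)^{-1}(D_1-D_2)\big)^{1/2}\,e^{(E_1-E_2)/2v}\,e^{-(S_1-S_2)/2v},$$
where $E_k=\min(S_A+S_k)$.

The gluing formula of [BFK] states that $\det(\Delta+\lambda)$ is the product of the Dirichlet determinants on the two sides of $\ell$, the regularized determinant of $D_A+D_k$, and a constant depending only on $\lambda$ and the metric near $\ell$. Multiply each law by $\det(\Delta+\lambda)^{-1/2}e^{-E_k/2v}$. The density then becomes $e^{-(S_1-S_2)/2v}$ times a constant independent of $A$.

Now let $\lambda\to0$. On each component, $\det(\Delta+\lambda)\sim\lambda\det'\Delta$, and the constant mode has variance $v/(\lambda\,\mathrm{Area})$. So the densities of these measures with respect to $\mathcal Z_k\nu_k$ tend to $1$, which proves (6.1).

The same Gaussian computation applies when $A$ is replaced by a zero boundary condition located in $[1,2]\times S^1$. Let $O$ be the resulting domain, and $\mathbb P_{O,k}$ the law of the limit field of Proposition 5.2, written with the prescribed jumps and extended by zero. Then
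$$\mathbb P_{O,1}=\frac R{m(O)}\,\mathbb P_{O,2}\quad\text{on }T',\qquad m(O)=\mathbb E_{O,2}[R].\tag{6.2}$$

Suppose that $\partial O$ lies in a thin annulus around a circle $\{t\}\times S^1$. By the maximum principle and interior estimates, the Dirichlet-to-Neumann operator of $O$ on $\ell$ differs from that of the circle by a small smooth kernel. Hence $m(O)$ varies by a factor at most $1+\varepsilon$ over such $O$, once the annulus is thin enough.

*Step 2. Choice of a thin annulus.* Let $\gamma=(\gamma_i)$ be essential circuits in the parts $[1,2]\times S^1$ of the $T_i$. Let $Z_{B_k}(\gamma)$ be the partition function beyond them with boundary height $0$. Put
$$r(\gamma)=\frac{Z_{B_1}(\gamma)}{Z_{B_2}(\gamma)}=\frac{q_1(\gamma)}{q_2(\gamma)},\qquad q_k(\gamma)=\frac{Z_{B_k}(\gamma)}{\prod_iZ(\gamma_i,\ell_i)},$$
where the $\ell_i$ are lattice circuits close to $\ell$.

By Lemma 3.5, $q_k$ decreases when any $\gamma_i$ moves towards $\ell$. By Lemmas 3.3 and 3.4(2), the total decrease of $\log q_k$ is bounded uniformly in $N$.

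Cut $[1,2]$ into many equal intervals. By the pigeonhole principle, and along a subsequence, one of them defines annuli $V_i\subset T_i$ such that
$$(1+\varepsilon)^{-1}\le\frac{r(\gamma)}{r_N}\le1+\varepsilon,\qquad(1+\varepsilon)^{-1}\le\frac{m(O)}{m_0}\le1+\varepsilon\tag{6.3}$$
for all $\gamma$ and $\partial O$ in $V=\bigcup V_i$. The numbers $r_N$ and $m_0$ do not depend on $A$.

*Step 3. Comparison in the presence of circuits.* Let $\mathcal L$ be the event that each $V_i$ contains an essential open circuit of height $0$. On $\mathcal L$, let $\gamma_i$ be the one closest to $A$. The *exterior data* are $\gamma$ and the configuration on the side of $A$.

By the Markov property, given these data, the rest is the Dirichlet model in $B_k$. The measures of the exterior data under $\nu_{N,1}$ and $\nu_{N,2}$ have ratio exactly $r(\gamma)Z_{N,2}/Z_{N,1}$.

Let $\chi\ge0$ be a continuous bump function supported in $[-1,1]$, and put $\chi_0=\prod_i\chi(h(\varphi_i))$. Record fields on $T'$ through a countable dense family of test functions. Let $\nu_k^{\mathcal L}$ be a subsequential limit of $\chi_0\mathbf 1_{\mathcal L}\,\nu_{N,k}$. By Lemma 6.1, $\nu_k^{\mathcal L}\le\chi_0\nu_k$.

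Under $\chi_0\mathbf 1_{\mathcal L}\nu_{N,2}$, the domain and the exterior field are jointly tight, because the full field and the Dirichlet part are. By Proposition 5.2, $\nu_2^{\mathcal L}$ is obtained from their limit law by adding a field with law $\mathbb P_{O,2}$. For $\nu_1^{\mathcal L}$ we use the exact ratio above and add a field with law $\mathbb P_{O,1}$ instead. Put
$$s=\lim\frac{r_N}{m_0}\cdot\frac{W_{N,2}}{W_{N,1}}\in[0,\infty].$$
If $s<\infty$, then (6.1)–(6.3) give
$$\nu_1^{\mathcal L}\le(1+\varepsilon)^2\,s\,\frac{\mathcal Z_2}{\mathcal Z_1}\,R\,\nu_2^{\mathcal L}\le(1+\varepsilon)^2s\,\chi_0\nu_1.\tag{6.4}$$

*Step 4. Forcing the circuits.* We construct $\Psi\ge0$ such that
$$\nu_1^{\mathcal L}(\Psi)\ge(1-\varepsilon)\,\nu_1(\chi_0\Psi)>0.\tag{6.5}$$

Choose disjoint concentric subannuli $V_i^\pm$ of $V_i$. Choose a smooth $f$ supported in $V$ and equal to $\pm1$ near $V_i^\pm$. Put $Y=X_N(df)/\|df\|^2$.

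Cover each $V_i^\pm$ by finitely many small squares $Q$, near which $f=\pm1$. Do this so that, for some $r>0$, every crossing of $V_i^\pm$ has a subpath of diameter at least $r$ in one of the squares. Fix a probability density $\varphi_Q$ in each $Q$. Call a configuration *$K$-bad* if one of the following holds for some $Q$ covering $V_i^\pm$:

* (a) $Q$ contains an odd path of diameter at least $r$ on which $|h-h(\varphi_Q)|\ge K$;
* (b) $|h(\varphi_Q)-h(\varphi_i)\mp Y|\ge K$.

Both events have small probability for large $K$, in the limit $N\to\infty$. For (b) this is tightness. For (a), contiguity and Lemma 6.1(i) reduce the claim to the plane. There, with high probability, $Q$ is surrounded by an open circuit within a large ball. Measure heights from the outermost one. Then $h(\varphi_Q)$ is tight by Lemma 3.4(3). By duality, an odd path on which $|h|>2k$ is surrounded by $k$ nested circuits of alternating spins, so Lemma 3.4(1) applies.

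Each of these events is also asymptotically independent of $Y$. For (b), the limiting Gaussian variables are uncorrelated. For (a), apply Proposition 5.1 to multiples of $f\mp1$, a function that vanishes near $Q$.

Put $\Psi=\chi(Y-3K-2)$. Since $f$ vanishes on the supports of the $\varphi_i$, we have $\nu_1(\chi_0\Psi)=C_0\,\mathbb E\Psi$, with $C_0>0$ independent of $K$. Here $\mathbb E$ refers to the limiting Gaussian law of $Y$. The cutoff $\chi_0$ allows only boundedly many additive constants, so the asymptotic independence gives
$$\limsup_N\nu_{N,1}(\chi_0\Psi;\,K\text{-bad})\le o_K(1)\,\mathbb E\Psi.$$

Suppose that $\chi_0\Psi\neq0$ and the configuration is not $K$-bad. Then $Y\ge3K+1$ and $|h(\varphi_i)|\le1$. So every odd crossing of $V_i$ has a point with $h>0$ in $V_i^+$ and a point with $h<0$ in $V_i^-$. By duality, $\mathcal L$ occurs. Taking $K$ large proves (6.5).

*Conclusion.* By (6.4) and (6.5), $s\ge(1-\varepsilon)(1+\varepsilon)^{-2}$. Exchanging the indices $1$ and $2$ gives the same bound for $1/s$. Thus $W_{N,1}/W_{N,2}=(1+O(\varepsilon))\,r_N/m_0$ for large $N$ in the subsequence. The same holds for $A'$, with the same $r_N/m_0$. Since $\varepsilon$ and the initial subsequence were arbitrary, the proposition follows. ∎

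## 7. Proof of main results

### 7.1. Proof of Theorem 1

Let $\beta$ be a nonseparating simple closed curve. For $j\in2\mathbb Z$, let $W_N(j)$ be the value of $W_N$ on $j$ times the class dual to $\beta$.

Let $B_1$ and $B_2$ be an annulus around $\beta$, with jumps $2$ and $0$ respectively across its core. Let $A$ and $A'$ be the complement of this annulus, with jumps $j$ and $0$ across a parallel curve. Proposition 6.2 gives
$$\frac{W_N(j+2)}{W_N(j)}\sim\frac{W_N(2)}{W_N(0)}\qquad\text{for every }j\in2\mathbb Z.$$

The symmetry $h\mapsto-h$ gives $W_N(-2)=W_N(2)$. So the case $j=-2$ shows that $W_N(2)/W_N(0)\to1$. Hence $W_N(j)/W_N(0)\to1$ for all $j$.

Every primitive class is dual to a simple closed curve. Therefore
$$\frac{Z_N(\Sigma,\psi)}{Z_N(\Sigma,0)}\longrightarrow e^{-\|\psi\|^2/2v}\qquad\text{for all }\psi\in H^1(\Sigma,2\mathbb Z).\tag{7.1}$$
Since $\psi_N$ is tight, it converges to the discrete Gaussian law of Section 2.2. Conditionally on $\psi_N=\psi$, the form $dh$ converges to $d\phi+\psi$ by Lemma 6.1. ∎

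### 7.2. Proof of Theorem 2

By (7.1) and tightness, it suffices to show that $W_N(\Sigma):=Z_N(\Sigma,0)/\mathcal Z(\Sigma,0)$ is asymptotic to $\prod_pa_N(d_p)$.

Start from $\Sigma\sqcup\bar\Sigma$, where $\bar\Sigma$ is the mirror image. To *fold* a segment of an edge of the tiling, cut both copies along it and glue each bank to its mirror image. Folding all edges turns $\Sigma\sqcup\bar\Sigma$ into disjoint copies of the double $\Pi$ of a unit square, one for each square of $\Sigma$.

Divide each edge into segments of lengths $\frac14,\frac12,\frac14$. Fold all the middle segments, one at a time. Then, at each vertex $p$, fold the $d_p$ incident segments in cyclic order. The intermediate surfaces are tiled by squares of side $\frac14$, so the preceding sections apply to them when $8$ divides $N$.

A fold changes the surface only in a thin regular neighborhood of the two copies of the segment. Both before and after the fold, these two arcs share zero, one or two endpoints. So the neighborhood consists of two discs, one disc or one annulus.

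By Proposition 6.2, the fold multiplies $W_N$ by a factor that, up to $1+o(1)$, depends only on $N$ and on this neighborhood. All middle segments therefore give the same factor $m_N$. The folds at $p$ together give a factor $e_N(d_p)$.

The tiling has $\sum_pd_p/4$ squares and $\sum_pd_p/2$ edges, and $W_N(\bar\Sigma)=W_N(\Sigma)$. Hence
$$W_N(\Sigma)^2\prod_pm_N^{d_p/2}e_N(d_p)=(1+o(1))\prod_pW_N(\Pi)^{d_p/4}.$$
The theorem follows with $a_N(d)=W_N(\Pi)^{d/8}\,m_N^{-d/4}\,e_N(d)^{-1/2}$. ∎
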